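\documentclass[12pt]{amsart}
\usepackage{amsfonts,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\inprod}[2]{\left\langle #1, #2 \right\rangle}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Law}{\mathcal{L}}
\renewcommand{\epsilon}{\varepsilon}

\allowdisplaybreaks[3]

\title[Maximal inequalities for random vectors with symmetries]
{Dimension-free maximal inequalities for random vectors with symmetries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Hardy--Littlewood maximal operator of an unconditional convex
body is bounded on $L_p$ for every $p>1$, with a constant depending only on $p$.
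The same holds for simplices, for every convex body with an irreducible symmetry
group, and for log-concave measures with these symmetries. For $p\le 3/2$ such
bounds were known for the cube, by a theorem of Bourgain, and for bodies with
small hyperplane projections, by a theorem of M\"uller. The symmetries enter
through a conditional central limit theorem which holds for every linear
functional. A squaring argument then converts its rate of convergence into a
range of exponents.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a log-concave random vector in $\R^n$, for instance a uniform random
point of a convex body. For $\theta\in S^{n-1}$ write
$$W_\theta=\inprod{X}{\theta},$$
and call $X$ {\em isotropic} if each $W_\theta$ is centered with variance $1$.
This paper concerns what can be said about $W_\theta$ for all $\theta$ at once,
and the consequences for the maximal operator
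$$M_Xf(x)=\sup_{t>0}\E|f(x+tX)|.$$
When $X$ is uniform in a convex body $K$, this is the Hardy--Littlewood maximal
operator $M_K$ formed with the dilates of $K$.

For typical $\theta$ the behavior of $W_\theta$ is now well understood. Klartag
\cite{Klartag1} solved the central limit problem for convex bodies, and has
recently shown that a typical marginal is within $C/n$ of normal
\cite{Klartag3}. The related Kannan--Lov\'asz--Simonovits conjecture has also
been proved; see \cite{BKL}. Results about a prescribed $\theta$ have usually
relied on symmetry. E.~Meckes and M.~Meckes \cite{MM} obtained such results
for vectors invariant under the reflections determined by a tight frame, a class
which contains both the unconditional vectors and the regular simplex. See
\cite{Klartag2,BC} for later work under symmetry assumptions.

The maximal operator is sensitive to the worst $\theta$, because its Fourier
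multipliers are the characteristic functions of the $W_\theta$. This connection
goes back to Bourgain \cite{Bourgain1}, in the paper which also gave rise to the
slicing problem. E.~M.~Stein had proved that for the Euclidean ball the $L_p$
norm of $M_K$ is bounded independently of $n$ for each $p>1$ (see \cite{SS}).
Using uniform estimates on the marginals, Bourgain proved the same for all
centrally symmetric $K$ when $p=2$. He \cite{Bourgain2} and Carbery
\cite{Carbery} extended this to $p>3/2$. Whether the bound holds for every $p>1$
is the main question of the subject; see the survey \cite{DGM}.

Two positive results are known in the range $1<p\le 3/2$. M\"uller \cite{Muller}
obtained a bound in terms of the largest hyperplane projection of $K$, which
covers the ball of $\ell_q^n$ for fixed $q<\infty$. His parameter is of order
$\sqrt n$ for the cube. The cube was settled much later by Bourgain
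\cite{Bourgain3}, with a proof that depends on its product structure and on
Pisier's holomorphic semigroup theorem. At the endpoint $p=1$, the weak type
constant of the cube tends to infinity with $n$ \cite{Aldaz}.

We answer the question affirmatively for all the vectors with reflection
symmetries considered in \cite{MM}, provided they are log-concave, and for all
log-concave vectors whose symmetry group is irreducible. Neither a product
structure nor central symmetry is needed. We do not settle the case of an
arbitrary convex body; the last remark of the paper shows where the method stops.

The proof has two parts. First, observe $X$ through Gaussian noise of size
$\delta$. Under our symmetry assumptions, the conditional law of {\em every}
$W_\theta$ is on average within about $\delta$ of normal, even if $W_\theta$
itself is far from normal. The quantity which controls this error is the Fisher
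information of the observation. Second, the same Fisher information bounds the
gradient of the linearized adjoint of $M_X$ at a function $\psi$ by a similar
operator applied to $\psi^2$. This allows the exponent to be doubled repeatedly.

Section \ref{S:statements} states the results and compares them with earlier
work. Section \ref{S:background} collects the tools we quote. The conditional
central limit theorem is proved in Section \ref{S:clt}, and the maximal
inequalities in Section \ref{S:squaring}.

\subsection*{Notation}

A {\em log-concave} random vector in $\R^n$ is one with a log-concave density.
The Euclidean norm is $|\cdot|$, and $P_E$ is the orthogonal projection onto a
subspace $E$. For matrices, $\|\cdot\|$ and $\|\cdot\|_{HS}$ are the operator and
Hilbert--Schmidt norms. We write $\|\cdot\|_p$ both for the norm of $L_p(\R^n)$
and for the norm of an operator on that space, and $p'=p/(p-1)$.

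The law of $X$ is $\Law(X)$, the standard normal law on $\R$ is $\gamma$, and
$d_{TV}$ is total variation distance, normalized to be the $L_1$ distance between
densities. Differential entropy is $h(\cdot)$ and mutual information is
$I(\cdot\,;\cdot)$.

Throughout, $G$ is a standard Gaussian vector independent of $X$. For
$\delta>0$, let $\varrho_\delta$ be the density of $X+\delta G$. Its {\em Fisher
information matrix} $J_\delta=J_\delta(X)$ is given by
$$\inprod{J_\delta\theta}{\theta}
 =\int\frac{(\partial_\theta\varrho_\delta)^2}{\varrho_\delta}.$$
We use the averaging operators
$$T_tf(x)=\E f(x+tX),\qquad H_\delta f(x)=\E f(x+\delta G).$$
The letters $c$ and $C$ stand for positive constants which may change from line
to line. They never depend on $n$, and dependence on other parameters is
indicated by a subscript or in the text.

\section{Statements of results}\label{S:statements}

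We consider two kinds of symmetry.
\begin{itemize}
\item[(R)] The law of $X$ is invariant under reflection in each of the hyperplanes
$u_1^\perp,\dots,u_m^\perp$, where the unit vectors $u_i$ span $\R^n$.
\item[(I)] There is an orthogonal decomposition $\R^n=E_1\oplus\dots\oplus E_r$,
and for each $i$ a group $\Gamma_i$ of orthogonal maps preserving the law of $X$,
such that $\Gamma_i$ fixes $E_i^\perp$ pointwise and acts irreducibly and
nontrivially on $E_i$.
\end{itemize}
Since a tight frame spans $\R^n$, (R) includes the hypothesis of
\cite[Theorem 1]{MM}. The case $r=1$ of (I) is that of an irreducible symmetry
group. Our main result is the following.

\begin{thm}\label{T:main}
Let $X$ be a log-concave random vector in $\R^n$ satisfying {\rm (R)} or
{\rm (I)}. Then for every $p>1$ and every $f\in L_p(\R^n)$,
$$\|M_Xf\|_p\le C_p\|f\|_p,$$
where $C_p$ depends only on $p$.
\end{thm}

\bigskip

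Under (R) the proof uses only classical tools. Under (I) it also uses a recent
bound on third moments, stated as Proposition \ref{P:third} below.

A convex body is {\em unconditional} if it is invariant under all changes of sign
of the coordinates.

\begin{cor}\label{T:uncon}
For every $p>1$ and every unconditional convex body $K\subset\R^n$,
$$\|M_K\|_p\le C_p.$$
\end{cor}

\bigskip

Corollary \ref{T:uncon} contains the theorems of Stein for the ball, of M\"uller
for $\ell_q^n$, and of Bourgain for the cube, with a single constant for all
$1\le q\le\infty$. It also applies to all Orlicz, Lorentz and mixed-norm balls.
The next examples are not unconditional in general, and several are not
centrally symmetric.

\begin{cor}\label{T:examples}
For every $p>1$, the bound $\|M_K\|_p\le C_p$ holds when $K$ is any of the
following bodies, regarded in its affine hull with the origin at its centroid:
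\begin{enumerate}
\item a simplex;
\item the unit ball of a unitarily invariant norm on real or complex rectangular
matrices, such as the operator norm or a Schatten norm;
\item the polytope of doubly stochastic matrices;
\item the set of positive semidefinite Hermitian matrices with trace $1$.
\end{enumerate}
\end{cor}

\bigskip

Theorem \ref{T:main} follows from the next two theorems. The first is the
conditional central limit theorem.

\begin{thm}\label{T:clt}
Let $X$ be an isotropic log-concave random vector in $\R^n$ and let
$0<\delta\le1$. Put $Y=X+\delta G$ and
$Z_\theta=(W_\theta-\E[W_\theta|Y])/\delta$. Then for every $\theta\in S^{n-1}$,
\begin{equation}\label{E:clt}
\E\, d_{TV}\bigl(\Law(Z_\theta|Y),\gamma\bigr)
 \le 4\delta^2\inprod{J_\delta\theta}{\theta}.
\end{equation}
Moreover, the following bounds hold.
\begin{enumerate}
\item\label{I:R} If $X$ satisfies {\rm (R)}, then $\|J_\delta\|\le C\delta^{-1}$.
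\item\label{I:trace} With no symmetry assumption,
$\frac1n\tr J_\delta\le C\delta^{-1}\sqrt{\log(2/\delta)}$.
\item\label{I:I} If $X$ satisfies {\rm (I)}, then
$\|J_\delta\|\le C_\kappa\delta^{-1-\kappa}$ for every $\kappa\in(0,1)$.
\end{enumerate}
\end{thm}

\bigskip

Thus under (R) the error in \eqref{E:clt} is at most $C\delta$ in every
direction. This includes the coordinate directions of the cube, in which
$W_\theta$ is uniform on an interval.

The second theorem involves no symmetry.

\begin{thm}\label{T:criterion}
Let $0\le\kappa<1$ and $\Lambda\ge1$. Let $X$ be an isotropic log-concave random
vector in $\R^n$ such that
\begin{equation}\label{E:hyp}
\|J_\delta\|\le\Lambda\delta^{-1-\kappa}\qquad\text{for } 0<\delta\le1.
\end{equation}
Then for every
$$p>\frac{1+2\kappa}{1+\kappa},$$
the norm $\|M_X\|_p$ is bounded by a constant depending only on $p$, $\kappa$ and
$\Lambda$.
\end{thm}

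\bigskip

The bound \eqref{E:hyp} is trivially true with $\kappa=1$, and at that value the
threshold equals the exponent $3/2$ of Bourgain and Carbery. Any power saving
over the trivial bound therefore enlarges their range.

Theorem \ref{T:criterion} also yields M\"uller's theorem, here without central
symmetry. If $X$ has density $\varrho$, define
$$Q(\theta)=\int_{\theta^\perp}\sup_{s\in\R}\varrho(y+s\theta)\,dy.$$
For the uniform measure on $K$ this equals
$\vol_{n-1}(P_{\theta^\perp}K)/\vol_n(K)$.

\begin{cor}\label{T:Muller}
If $X$ is isotropic and log-concave and $p>1$, then $\|M_X\|_p$ is bounded in
terms of $p$ and $\sup_{\theta\in S^{n-1}}Q(\theta)$ alone.
\end{cor}

\bigskip

The gain over \cite{Muller} in Theorem \ref{T:main} comes from the fact that
$J_\delta$ is a quadratic form, while $Q$ is not. For the cube, $Q$ is bounded on
the coordinate vectors but has order $\sqrt n$ on the diagonal. A diagonal
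quadratic form, in contrast, is controlled by its values on the coordinate
vectors.

\section{Background on marginals and Gaussian smoothing}\label{S:background}

Marginals, conditional laws on affine subspaces, and convolutions of log-concave
laws are log-concave \cite{Prekopa}. If $X$ is isotropic and log-concave, then
the density $\varrho^\theta$ of $W_\theta$ is unimodal and satisfies
$\varrho^\theta(s)\le\min\{1,Ce^{-c|s|}\}$; see \cite{LV}. In particular,
$\int(1+|s|)\,|d\varrho^\theta(s)|\le C$. Let $m(\xi)=\E e^{i\inprod{\xi}{X}}$,
so that $T_t$ is the Fourier multiplier $m(t\xi)$. Integrating by parts as in
\cite{Bourgain1} gives the first two of the estimates
\begin{equation}\label{E:Fourier}
\begin{gathered}
|m(\xi)|\le \frac{C}{|\xi|},\qquad |t\,\partial_t m(t\xi)|\le C,\\
|m(\xi)-1|\le|\xi|,\qquad |\partial_t^k m(t\xi)|\le C_k|\xi|^k.
\end{gathered}
\end{equation}
The last two follow from the moment bounds for $W_\theta$.

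Next we recall some properties of Fisher information. If $Y=X+\delta G$, then
$\nabla\log\varrho_\delta(Y)=-\E[G|Y]/\delta$. Hence for a unit vector $\theta$,
\begin{equation}\label{E:score}
\delta^2\inprod{J_\delta\theta}{\theta}
 =\E\bigl(\E[\inprod{G}{\theta}|Y]\bigr)^2
 =1-\delta^{-2}\,\E\Var(W_\theta|Y).
\end{equation}
It follows that $\|J_\delta\|\le\delta^{-2}$. The matrix $J_\delta$ is unchanged
by translations of $X$, commutes with every orthogonal map preserving $\Law(X)$,
and scales by
$$J_\delta(wX)=w^{-2}J_{\delta/w}(X).$$
Its trace is nonincreasing in $\delta$ and lower semicontinuous under weak
convergence of $X$. De Bruijn's identity states that
$\frac{d}{ds}h(X+\sqrt s\,G)=\frac12\tr J_{\sqrt s}$; see \cite{CT} for this and
the other information-theoretic facts used below.

Conditioning can only increase $J_\delta$, in the following sense. Let $E$ be a
subspace, and let $\omega$ be a random element which determines $P_{E^\perp}X$,
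with $(X,\omega)$ independent of $G$. Then for $\theta\in E$,
\begin{equation}\label{E:condition}
\inprod{J_\delta(X)\theta}{\theta}
 \le\E\inprod{J_\delta(P_EX|\omega)\theta}{\theta},
\end{equation}
where the matrix on the right belongs to the conditional law on $E$. Indeed, $Y$
is a function of $(P_EY,\omega,P_{E^\perp}G)$, and $P_{E^\perp}G$ is independent
of $(X,\omega,P_EG)$. So \eqref{E:condition} follows from \eqref{E:score} and
Jensen's inequality.

We use two classical results on the heat semigroup \cite{EStein}. Put
$R_j=H_{2^j}-H_{2^{j+1}}$. For $1<p<\infty$,
\begin{equation}\label{E:LP}
\Bigl\|\sup_{\delta>0}|H_\delta f|\Bigr\|_p
 +\Bigl\|\Bigl(\sum_{j\in\Z}|R_jf|^2\Bigr)^{1/2}\Bigr\|_p\le C_p\|f\|_p.
\end{equation}
The first term is bounded by Stein's maximal theorem. The second is bounded by
his inequality for the $g$-function, after an application of the Cauchy--Schwarz
inequality on each dyadic interval.

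We also use a Gaussian gradient estimate familiar from Pisier's work
\cite{Pisier}. For a unit vector $\theta$ we have
$\delta\,\partial_\theta H_\delta f(x)=\E[\inprod{G}{\theta}f(x+\delta G)]$.
H\"older's inequality thus gives the pointwise bound
$\delta|\nabla H_\delta f|\le C_p(H_\delta|f|^p)^{1/p}$. Integrating and
dualizing, we find that every vector field $\Psi$ satisfies
\begin{equation}\label{E:div}
\|\dv H_\delta\Psi\|_q\le C_q\,\delta^{-1}\bigl\||\Psi|\bigr\|_q,
\qquad 1<q<\infty.
\end{equation}

Finally, parts \ref{I:trace} and \ref{I:I} of Theorem \ref{T:clt} rely on the
following bound. It appears in \cite{Letwin}, and in \cite{Bizeul} as an
adaptation of the argument of Chen and Klartag \cite{CK}.

\begin{prop}[Letwin]\label{P:third}
If $Z$ is an isotropic log-concave random vector in $\R^n$ and $u\in\R^n$, then
$$\bigl\|\E[\inprod{Z}{u}Z\otimes Z]\bigr\|_{HS}^2\le 8|u|^2.$$
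\end{prop}

\section{Proof of Theorem \ref{T:clt}}\label{S:clt}

\begin{proof}[Proof of \eqref{E:clt}]
We apply Stein's method. Let $Z$ be a centered random variable with density
$e^{-U}$, where $U(z)-z^2/2$ is convex. We claim that
\begin{equation}\label{E:Stein}
d_{TV}(\Law(Z),\gamma)\le4(1-\Var Z).
\end{equation}
Replacing $Z$ by $\sqrt{1-s}\,Z+\sqrt s\,N$, with $N$ an independent standard
normal variable, and letting $s\to0$, we may assume that $U$ is smooth and $U''$
is bounded.

For continuous $f$ with $\|f\|_\infty\le1$, the bounded solution $g$ of
$g'(z)-zg(z)=f(z)-\int f\,d\gamma$ satisfies $\|g'\|_\infty\le4$
\cite[Lecture II]{CStein}. The function $v(z)=U'(z)-z$ is nondecreasing, and
$\E v(Z)=0$. Let $Z'$ be an independent copy of $Z$. Integration by parts gives
\begin{align*}
\Bigl|\E f(Z)-\int f\,d\gamma\Bigr|=|\E v(Z)g(Z)|
&=\tfrac12\bigl|\E(v(Z)-v(Z'))(g(Z)-g(Z'))\bigr|\\
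&\le 2\,\E(v(Z)-v(Z'))(Z-Z')\\
&=4(1-\Var Z),
\end{align*}
which proves \eqref{E:Stein}.

Given $Y=y$, the density of $X$ is a log-concave function times
$e^{-|x-y|^2/2\delta^2}$. By Pr\'ekopa's theorem, \eqref{E:Stein} therefore
applies to the conditional law of $Z_\theta$. Taking expectations and using
\eqref{E:score} proves \eqref{E:clt}.
\end{proof}

\bigskip

The reflection case reduces to a computation in one dimension.

\begin{lemma}\label{L:Q}
If $X$ is log-concave, then
$\inprod{J_\delta\theta}{\theta}\le CQ(\theta)/\delta$ for all
$\theta\in S^{n-1}$ and $\delta>0$.
\end{lemma}

\begin{proof}
We first show that a uniform random variable on $[-w,w]$ has
$J_\delta\le C/(w\delta)$. For $w\le\delta$ this follows from
$J_\delta\le\delta^{-2}$, so let $w>\delta$. With $\Phi$ the standard normal
distribution function,
$$\varrho_\delta(y)=\frac{\Phi(a)-\Phi(b)}{2w},\qquad
 a=\frac{y+w}{\delta},\quad b=\frac{y-w}{\delta}.$$
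For $y\ge0$ we have $|b|\le a$, so
$|\varrho_\delta'(y)|\le\Phi'(b)/(2w\delta)$. We also have
$a\ge\max\{1,b+2\}$, which implies $\Phi(a)-\Phi(b)\ge c(1-\Phi(b))$. By
symmetry,
$$J_\delta\le\frac{C}{w\delta}\int_\R\frac{\Phi'(b)^2}{1-\Phi(b)}\,db
 \le\frac{C}{w\delta}.$$

In general, choose $\zeta$ so that $(X,\zeta)$ is uniform in the region under
the graph of the density $\varrho$, and let $\omega=(P_{\theta^\perp}X,\zeta)$.
Given $\omega=(y,z)$, the variable $W_\theta$ is uniform on the interval
$\{s:\varrho(y+s\theta)>z\}$. Let $\ell(\omega)$ be the length of this interval.
Then $\ell$ is also the density of $\omega$, so
$\E\,\ell(\omega)^{-1}=Q(\theta)$. Now apply \eqref{E:condition}.
\end{proof}

\begin{proof}[Proof of part \ref{I:R}]
The matrix $J_\delta$ commutes with the reflection in $u_i^\perp$, so $u_i$ is an
eigenvector of $J_\delta$. Since the $u_i$ span $\R^n$,
$$\|J_\delta\|=\max_i\inprod{J_\delta u_i}{u_i}.$$
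On each line parallel to $u_i$, the density is log-concave and symmetric about
$u_i^\perp$, so it is largest on $u_i^\perp$. Thus $Q(u_i)$ is the density of
$W_{u_i}$ at $0$, which is at most $1$. Lemma \ref{L:Q} completes the proof.
\end{proof}

\bigskip

For part \ref{I:trace} we show that a Gaussian vector is, up to a small error, a
conditional expectation of a multiple of $X$. The proof uses Eldan's stochastic
localization \cite{Eldan}. It follows the approach of Bizeul and Klartag
\cite{BK} to comparing Gaussian and log-concave vectors, but controls a trace, as
in Guan's work \cite{Guan}, in place of an extreme eigenvalue. This avoids a
factor of $\log n$.

\begin{lemma}\label{L:domination}
Let $X$ be isotropic, log-concave and bounded, and let $k\ge1$ be an integer.
There is a coupling of a copy $X'$ of $X$ with a standard Gaussian vector $N$
such that
$$\E\bigl|N-6\sqrt k\,\E[X'|N]\bigr|^2\le n(e/4)^k.$$
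\end{lemma}

\begin{proof}
Let $\mu=\Law(X)$ and let $B$ be a standard Brownian motion in $\R^n$. Let
$\mu_t$ be the probability measure proportional to
$\exp(\inprod{b_t}{x}-\frac12\inprod{S_tx}{x})\,d\mu(x)$, with mean $a_t$ and
covariance $\Sigma_t$, where $b_0=0$, $S_0=0$ and
$$db_t=\Sigma_t^{-1/2}dB_t+\Sigma_t^{-1}a_t\,dt,\qquad dS_t=\Sigma_t^{-1}dt.$$
The coefficients are smooth functions of $(b_t,S_t)$, and are bounded as long as
$\Sigma_t^{-1}$ is. Each $\mu_t$ is log-concave. By It\^o's formula (see
\cite{Eldan}), $\mu_t$ is a measure-valued martingale, and
$$da_t=\Sigma_t^{1/2}dB_t,\qquad
 d\Sigma_t=\sum_{i=1}^n\Sigma_t^{1/2}\tau_i\Sigma_t^{1/2}\,dB_{t,i}
 -\Sigma_t\,dt.$$
Here $\tau_i=\E[Z_i\,Z\otimes Z]$, where $Z$ is distributed as the image of
$\mu_t$ under $x\mapsto\Sigma_t^{-1/2}(x-a_t)$. The third moment tensor is
symmetric, so Proposition \ref{P:third} gives $\sum_i\tau_i^2\le8I_n$.

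The second derivative of $\Sigma\mapsto\tr\Sigma^{-k}$ in the direction
$\Sigma^{1/2}\tau\Sigma^{1/2}$ is
$$k\sum_{j=0}^k\tr\bigl(\Sigma^{-j}\tau\Sigma^{-(k-j)}\tau\bigr)
 \le k(k+1)\tr\bigl(\Sigma^{-k}\tau^2\bigr).$$
The inequality follows from the weighted arithmetic-geometric mean inequality in
an eigenbasis of $\Sigma$. Hence the drift of $\tr\Sigma_t^{-k}$ is at most
$$\bigl(k+4k(k+1)\bigr)\tr\Sigma_t^{-k}\le9k^2\tr\Sigma_t^{-k}.$$
Stopping when this trace reaches a large level shows that the process exists for
all time, and Fatou's lemma gives
\begin{equation}\label{E:inverse}
\E\tr\Sigma_t^{-k}\le ne^{9k^2t}.
\end{equation}

Let $\widetilde B$ be an independent Brownian motion. Using functional calculus,
set $C_t=\min\{I_n,\frac12\Sigma_t^{-1/2}\}$ and $C_t'=(I_n-C_t^2)^{1/2}$, and
define
$$dB^1=C_t\,dB+C_t'\,d\widetilde B,\qquad dB^2=C_t'\,dB-C_t\,d\widetilde B.$$
By L\'evy's theorem $(B^1,B^2)$ is a Brownian motion in $\R^{2n}$, and
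$dB=C_t\,dB^1+C_t'\,dB^2$. With $F_t=(\frac12I_n-\Sigma_t^{1/2})_+$ and
$t_0=1/(9k)$, we get
$$a_{t_0}=\tfrac12B^1_{t_0}-\int_0^{t_0}F_t\,dB^1_t
 +\int_0^{t_0}\Sigma_t^{1/2}C_t'\,dB^2_t.$$
Every centered square-integrable function of $B^1$ is a stochastic integral
against $B^1$. The last term above therefore has conditional mean $0$ given
$B^1$.

Let $N=B^1_{t_0}/\sqrt{t_0}$, and given $(B,\widetilde B)$ sample $X'$ from
$\mu_{t_0}$. Then $X'$ has law $\mu$ and $\E[X'|N]=\E[a_{t_0}|N]$. Since
$2/\sqrt{t_0}=6\sqrt k$,
$$\E\bigl|N-6\sqrt k\,\E[X'|N]\bigr|^2
 \le\frac4{t_0}\int_0^{t_0}\E\tr F_t^2\,dt.$$
Now $4\tr F_t^2$ is at most the number of eigenvalues of $\Sigma_t$ below $1/4$,
and this number is at most $4^{-k}\tr\Sigma_t^{-k}$. The lemma follows from
\eqref{E:inverse}.
\end{proof}

\begin{proof}[Proof of part \ref{I:trace}]
By conditioning on a large ball, renormalizing and passing to the limit, we may
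assume that $X$ is bounded. Let $k=\lceil3\log(2/\delta)\rceil$, so that
$(e/4)^k\le\delta$. Take $(X',N)$ from Lemma \ref{L:domination}, independent of
$X$, and write
$$N=N_1+N_2,\qquad N_1=6\sqrt k\,\E[X'|N].$$
Let $\eta=\delta/\sqrt3$, let $G',G''$ be further independent standard Gaussian
vectors, and put
$$V=X+\eta G',\qquad O_1=V+\eta N_1,\qquad O_2=\eta(G''+N_2).$$
Then $O_1+O_2=X+\eta(G'+G''+N)$. By de Bruijn's identity and the monotonicity of
Fisher information,
$$I(N;O_1+O_2)=h(X+\sqrt3\,\eta G)-h(X+\sqrt2\,\eta G)
 \ge\frac{\eta^2}{2}\tr J_\delta.$$
On the other hand, $O_1$ and $O_2$ are independent given $N$, so
$$I(N;O_1+O_2)\le I(N;O_1)+I(N;O_2).$$
The second term is at most $\frac12\E|N_2|^2\le n\delta/2$.

For the first term, let $e^{-U}$ be the density of $V$ and let
$a=6\sqrt k\,\eta$. Adding independent noise to $X'$ gives a copy $V'$ of $V$
with $\eta N_1=a\,\E[V'|N]$. Since $U$ is convex,
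$$h\Bigl(\frac{O_1}{1+a}\Bigr)\le\E\,U\Bigl(\frac{V+a\,\E[V'|N]}{1+a}\Bigr)
 \le\E\,U(V)=h(V).$$
Hence $I(N;O_1)=h(O_1)-h(V)\le n\log(1+a)\le na$. Altogether,
$\delta^2\tr J_\delta\le Cn\delta\sqrt k$.
\end{proof}

\begin{proof}[Proof of part \ref{I:I}]
The matrix $J_\delta$ commutes with $\Gamma_i$, so it preserves the fixed space
$E_i^\perp$ of $\Gamma_i$, and hence also $E_i$. It is therefore enough to bound
$\inprod{J_\delta\theta}{\theta}$ for a unit vector $\theta$ in one block
$E=E_i$.

Let $\omega=P_{E^\perp}X$. The conditional law of $P_EX$ given $\omega$ is
log-concave and $\Gamma_i$-invariant. By irreducibility it is centered, its
covariance is a multiple $w(\omega)^2$ of the identity, and its Fisher
information matrix is a multiple of the identity too. We apply part
\ref{I:trace} to this law, after rescaling, when $\delta\le w$, and the trivial
bound when $\delta>w$. This gives
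$$\delta^2\inprod{J_\delta(P_EX|\omega)\theta}{\theta}
 \le C_\kappa(\delta/w)^{1-\kappa}.$$
By \eqref{E:condition} it remains to bound $\E w^{\kappa-1}$. We have
$\E[W_\theta^2|\omega]=w^2$, and the density of $W_\theta$ is at most $1$. So for
$s>0$, Chebyshev's inequality gives
$$\tfrac34\,\Prob[w\le s]\le\Prob[|W_\theta|\le2s]\le4s.$$
Consequently $\E w^{\kappa-1}\le C/\kappa$.
\end{proof}

\section{Proof of Theorem \ref{T:criterion} and its consequences}
\label{S:squaring}

Let $X$ satisfy the hypotheses of Theorem \ref{T:criterion}. Since
$\|J_\delta\|\le\delta^{-2}$, the bound \eqref{E:hyp} holds for all $\delta>0$.
Constants in this section may depend on $\kappa$, $\Lambda$ and the exponents
involved.

The density of $X$ belongs to every $L_q$. Hence, if $f_j\to f$ in $L_p$, then
$T_tf_j(x)\to T_tf(x)$ for all $t$ and $x$. By Fatou's lemma, it suffices to
prove maximal inequalities for smooth compactly supported $f$.

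Most of the work concerns the local operator
$$M_0f=\sup_{1\le t\le2}|T_tf|.$$
The next proposition is the central step. Passing from $\psi$ to $\psi^2$ in
order to double an exponent is an old device, seen in Cotlar's treatment of the
Hilbert transform and in proofs of Rosenthal's inequality. What makes it work
here is the pointwise estimate \eqref{E:pointwise}.

\begin{prop}\label{P:doubling}
We have $\|M_0\|_2\le C$. Suppose that $q\ge2$ and $\|M_0\|_{q'}\le N$, and that
$p\le2$ satisfies
\begin{equation}\label{E:range}
\frac1{p'}>\frac{\kappa+1/q}{2(1+\kappa)}.
\end{equation}
Then $\|M_0\|_p$ is bounded in terms of $p,q,N,\kappa$ and $\Lambda$.
\end{prop}

\begin{proof}
Let $\epsilon\in(0,1)$, to be chosen at the end, and let
$k=\lceil q/\epsilon\rceil$. Fix a smooth function $\varphi$ supported in
$(-\frac12,\frac12)$ with $\int\varphi=1$ and $\int s^j\varphi(s)\,ds=0$ for
$1\le j<k$. The function $\chi(s)=2\varphi(2s)-\varphi(s)$ has vanishing moments
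of orders $0,\dots,k-1$. Telescoping gives, for $1\le t\le 2$,
\begin{equation}\label{E:telescope}
T_tf=\int\varphi(s)T_{t+s}f\,ds
 +\sum_{\lambda=1,2,4,\dots}\int\chi(s)T_{t+s/\lambda}f\,ds.
\end{equation}
The first term is at most $C\int_{1/2}^{5/2}T_u|f|\,du$ in absolute value,
uniformly in $t$, and so is harmless on every $L_p$.

Fix $\lambda$. To handle the supremum over $t$ of the corresponding term, fix a
measurable function $t(\cdot):\R^n\to[1,2]$ and consider the linear operator
$$Lf(x)=\int_{1/2}^{5/2}w_u(x)\,T_uf(x)\,du,\qquad
 w_u(x)=\lambda\chi\bigl(\lambda(u-t(x))\bigr).$$
All our bounds on $L$ will be uniform in $t(\cdot)$.

\medskip
{\em Bounds on $L_1$ and $L_2$.}
Since $|w_u|\le C\lambda$, we have $\|L\|_1\le C\lambda$. For $1\le j\le k$,
Taylor's formula and the moment conditions on $\chi$ give
\begin{align*}
|Lf(x)|&\le C\lambda^{1-j}\int_{|u-t(x)|\le1/(2\lambda)}
 |\partial_u^jT_uf(x)|\,du\\
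&\le C\lambda^{\frac12-j}
 \Bigl(\int_{1/2}^{5/2}|\partial_u^jT_uf(x)|^2\,du\Bigr)^{1/2}.
\end{align*}
Taking $j=1$, Plancherel's theorem and \eqref{E:Fourier} give
\begin{equation}\label{E:L2}
\|L\|_2\le C\lambda^{-1/2}.
\end{equation}
Summing over $\lambda$ in \eqref{E:telescope} proves that $\|M_0\|_2\le C$; for
this assertion any fixed choice of $k$ will do.

\medskip
{\em Low frequencies.}
Let $\sigma=\lambda^{\epsilon-1}$ and $r=(2q)'$. Take $j=k$ above, with
$H_\sigma f$ in place of $f$. Since
$|\xi|^ke^{-\sigma^2|\xi|^2/2}\le C\sigma^{-k}$, we get
$$\|LH_\sigma\|_2\le C\lambda^{\frac12-k}\sigma^{-k}
 =C\lambda^{\frac12-\epsilon k}.$$
Also $\|LH_\sigma\|_1\le C\lambda$. Interpolation to $L_r$ puts weight $1/q$ on
the $L_2$ bound, so
\begin{equation}\label{E:low}
\|LH_\sigma\|_r\le C\lambda^{1-\epsilon k/q}\le C.
\end{equation}

\medskip
{\em High frequencies.}
Let $\psi$ be bounded with compact support, and put $S=L^*\psi$. If
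$\varrho_{u,\delta}$ denotes the density of $uX+\delta G$, then
$$H_\delta S(z)=\int_{1/2}^{5/2}\!\int_{\R^n}
 (w_u\psi)(z-y)\,\varrho_{u,\delta}(y)\,dy\,du.$$
For every unit vector $\theta$ and every $u\in[\frac12,\frac52]$, scaling and
\eqref{E:hyp} give
$$\int\frac{(\partial_\theta\varrho_{u,\delta})^2}{\varrho_{u,\delta}}
 =u^{-2}\inprod{J_{\delta/u}\theta}{\theta}\le2\Lambda\delta^{-1-\kappa}.$$
Differentiate the kernel in the formula for $H_\delta S$, apply the
Cauchy--Schwarz inequality in $(y,u)$, and take the supremum over $\theta$. The
result is
$$|\nabla H_\delta S(z)|^2\le C\delta^{-1-\kappa}
 \int_{1/2}^{5/2}\!\int_{\R^n}
 (w_u^2|\psi|^2)(z-y)\,\varrho_{u,\delta}(y)\,dy\,du.$$
Now $w_u^2\le C\lambda v_u$, where $v_u(x)$ equals $\lambda$ if
$|u-t(x)|\le1/(2\lambda)$ and $0$ otherwise. Define
$L_+f=\int v_uT_uf\,du$. We have shown that
\begin{equation}\label{E:pointwise}
|\nabla H_\delta S|^2\le C\lambda\,\delta^{-1-\kappa}\,H_\delta L_+^*(|\psi|^2).
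\end{equation}
Since $\int v_u(x)\,du=1$, we have $|L_+f|\le\sup_{1/2\le u\le4}|T_uf|$. This
supremum is at most the sum of three dilates of $M_0$ applied to $f$. Therefore
$\|L_+^*\|_q=\|L_+\|_{q'}\le3N$. Taking $L_q$ norms in \eqref{E:pointwise}
yields
\begin{equation}\label{E:gradient}
\bigl\||\nabla H_\delta S|\bigr\|_{2q}
 \le C(N\lambda)^{1/2}\delta^{-(1+\kappa)/2}\|\psi\|_{2q}.
\end{equation}

By the heat equation,
$$S-H_\sigma S=-\int_0^\sigma\delta\,\Delta H_\delta S\,d\delta
 =-\int_0^\sigma\delta\,\dv H_{\delta/\sqrt2}
 \bigl(\nabla H_{\delta/\sqrt2}S\bigr)\,d\delta.$$
Apply \eqref{E:div} and \eqref{E:gradient}. The resulting integral converges
because $\kappa<1$, and
$$\|S-H_\sigma S\|_{2q}\le C(N\lambda\sigma^{1-\kappa})^{1/2}\|\psi\|_{2q}
 \le CN^{1/2}\lambda^{(\kappa+\epsilon)/2}\|\psi\|_{2q}.$$
By duality this bounds $\|L-LH_\sigma\|_r$. Together with \eqref{E:low}, it gives
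\begin{equation}\label{E:Lr}
\|L\|_r\le C(1+N)^{1/2}\lambda^{(\kappa+\epsilon)/2}.
\end{equation}

\medskip
{\em Interpolation.}
Condition \eqref{E:range} says that
$$\frac1{p'}=\frac{1-\vartheta}{2}+\frac{\vartheta}{2q}
 \qquad\text{for some }0\le\vartheta<\frac1{1+\kappa}.$$
By \eqref{E:L2} and \eqref{E:Lr},
$$\|L\|_p\le C(1+N)^{1/2}\lambda^{(\vartheta(1+\kappa+\epsilon)-1)/2}.$$
Choose $\epsilon$ so small that the exponent of $\lambda$ is negative. The bounds
are then summable over $\lambda$ in \eqref{E:telescope}.
\end{proof}

\bigskip

It remains to pass from $1\le t\le2$ to all $t>0$. This is done by Carbery's
almost-orthogonality argument \cite{Carbery}, which builds on that of Nagel,
Stein and Wainger \cite{NSW}. We include the details, since $X$ need not be
centrally symmetric.

\begin{proof}[Proof of Theorem \ref{T:criterion}]
The map $x\mapsto(\kappa+x)/(2+2\kappa)$ is an increasing contraction with fixed
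point $\kappa/(1+2\kappa)$. Start from $1/q=1/2$ and apply Proposition
\ref{P:doubling} finitely many times. This shows that $\|M_0\|_{p}\le C$
whenever $p\le2$ and $1/p'>\kappa/(1+2\kappa)$, that is, whenever
$$p_*:=\frac{1+2\kappa}{1+\kappa}<p\le2.$$

Since $M_X$ is a contraction on $L_\infty$, it is enough to treat $p_*<p<2$. Fix
$p_0\in(p_*,p)$ and a finite set $F\subset\Z$. Define
$$U_jf=\sup_{2^j\le t\le2^{j+1}}|T_tf-H_{2^j}f|,\qquad
 Uf=\max_{j\in F}U_jf.$$
By dilation invariance, each $U_j$ has norm at most $C$ on $L_{p_0}$ and on
$L_p$. In particular $B=\|U\|_p$ is finite. In view of \eqref{E:LP}, it suffices
to bound $B$ independently of $F$. For $l\in\Z$ put
$$V_lf=\Bigl(\sum_{j\in F}|U_jR_{j+l}f|^2\Bigr)^{1/2}.$$
Since $\sum_jR_jf$ converges uniformly to $f$, we have $Uf\le\sum_lV_lf$.

We first bound $V_l$ on $L_2$. Let $\alpha(s)=\min\{s,1/s\}$. For
$2^j\le t\le2^{j+1}$, by \eqref{E:Fourier}, the multiplier of $T_t-H_{2^j}$ is at
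most $C\alpha(2^j|\xi|)$ in absolute value, and that of $t\,\partial_tT_t$ is at
most $C$. The multiplier of $R_{j+l}$ is at most $C\alpha(2^{j+l}|\xi|)^2$.
Because $\alpha(s)\alpha(2^ls)\le2^{-|l|}$,
$$\sum_j\alpha(2^j|\xi|)^2\alpha(2^{j+l}|\xi|)^4\le C4^{-|l|},\qquad
 \sum_j\alpha(2^{j+l}|\xi|)^4\le C.$$
Any smooth function $g$ satisfies
$$\sup_{2^j\le t\le2^{j+1}}|g(t)|^2
 \le|g(2^j)|^2+2\int_{2^j}^{2^{j+1}}|g(t)|\,|tg'(t)|\,\frac{dt}{t}.$$
Apply this to $g(t)=(T_t-H_{2^j})R_{j+l}f(x)$, integrate in $x$, and sum over
$j$. The Cauchy--Schwarz inequality and Plancherel's theorem give
\begin{equation}\label{E:V2}
\|V_l\|_2\le C2^{-|l|/2}.
\end{equation}

Next consider the map $(g_j)_{j\in F}\mapsto(U_jg_j)_{j\in F}$. Its norm on
$L_{p_0}(\ell_{p_0})$ is at most $C$. With $g=\max_j|g_j|$, the positivity of
$T_t$ and $H_\delta$ gives
$$\max_{j\in F}U_jg_j\le Ug+2\sup_{\delta>0}H_\delta g.$$
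So by \eqref{E:LP} its norm on $L_p(\ell_\infty)$ is at most $B+C$. Linearize the
suprema and apply the Riesz--Thorin theorem for mixed norms, with weight
$\beta=1-p_0/2$ on the second bound. The map then has norm at most
$C(1+B)^\beta$ on $L_r(\ell_2)$, where
$$\frac1r=\frac12+\frac\beta p,\qquad p_0<r<p.$$
By \eqref{E:LP}, it follows that $\|V_l\|_r\le C(1+B)^\beta$. Since $r<p<2$,
interpolation with \eqref{E:V2} gives
$$\|V_l\|_p\le C(1+B)^\beta2^{-c|l|}.$$
Summing over $l$ yields $B\le C(1+B)^\beta$. As $B$ is finite and $\beta<1$, we
conclude that $B\le C$.
\end{proof}

\bigskip

\begin{proof}[Proof of Theorem \ref{T:main}]
Under either hypothesis, the symmetries have no common nonzero fixed vector, so
$\E X=0$. The covariance matrix $\Sigma$ of $X$ commutes with the symmetries.
Hence $\Sigma^{-1/2}X$ is isotropic and satisfies the same hypothesis. An
invertible linear change of variables does not alter $\|M_X\|_p$, so we may
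assume that $X$ is isotropic. Given $p>1$, choose $\kappa\in(0,1)$ with
$(1+2\kappa)/(1+\kappa)<p$. Part \ref{I:R} or part \ref{I:I} of Theorem
\ref{T:clt} gives \eqref{E:hyp} with $\Lambda$ depending only on $\kappa$, and
Theorem \ref{T:cri terion} applies.
\end{proof}

\begin{proof}[Proof of Corollaries \ref{T:uncon}, \ref{T:examples} and
\ref{T:Muller}]
An unconditional body satisfies (R) with the coordinate vectors. A simplex with
centroid at the origin is a linear image of a regular one, which satisfies (R)
with the directions of its edges.

The other bodies in Corollary \ref{T:examples} satisfy (I) with $r=1$. For
rectangular matrices, use left and right multiplication by orthogonal or unitary
matrices. For doubly stochastic matrices, use permutations of the rows and of the
columns, which act irreducibly on the matrices with zero row and column sums.
For the last body, use unitary conjugation, which acts irreducibly on the
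traceless Hermitian matrices.

Corollary \ref{T:Muller} follows from Lemma \ref{L:Q} and Theorem
\ref{T:criterion} with $\kappa=0$.
\end{proof}

\bigskip

{\bf Remarks}
\begin{enumerate}
\item By \eqref{E:score} and Jensen's inequality, the bound \eqref{E:hyp} is
inherited by orthogonal projections of $X$. The conclusion of Theorem
\ref{T:main} therefore holds for every marginal of a vector satisfying (R) or
(I), although such a marginal may have no symmetries.

\item Part \ref{I:trace} of Theorem \ref{T:clt} shows that every isotropic
log-concave vector obeys the required bound in an average direction. A few
directions can nevertheless be bad. Let $X$ be uniform in
$$\bigl\{(s,y,z)\in\R\times\R^d\times\R^d:\
 |y|\le\sqrt d+s,\ |z|\le\sqrt d-s\bigr\},$$
which is isotropic up to bounded factors. For $d^{-1/2}\le\delta\le1$, one can
check that the function $|y|-s$, evaluated at $X+\delta G$, has variance
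$O(\delta^2)$. By the Cram\'er--Rao inequality, the Fisher information in the
direction of the $s$-axis is then at least $c\delta^{-2}$. This does not suggest
that the maximal inequality fails for this body. It does show that a proof for
all convex bodies needs a replacement for \eqref{E:hyp} which tolerates such
directions.
\end{enumerate}

\end{document}
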